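# Asymptotically sharp bounds for k-regular maps and hyperplane equipartitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the least $N$ admitting a $k$-regular map $\mathbb R^d\to\mathbb R^N$ is $(1+o(1))dk$ as $k\to\infty$, uniformly for $d\ge3\log_2k$. For every prime power $k$, we prove the conjecture of Buczyński, Januszkiewicz, Jelisiejew and Michałek on $k$-regular maps of $\mathbb C^m$ up to an error $O_k(\log^2m)$. The main tool is a Borsuk–Ulam theorem for $(\mathbb Z/p)^n$ in which a characteristic number needs only small $p$-adic valuation, instead of being prime to $p$. The same theorem proves the asymptotic form of Ramos's conjecture on hyperplane mass partitions.

## 1. Introduction

A continuous map into a real or complex vector space is *$k$-regular* if it sends any $k$ distinct points to linearly independent vectors. Let $N_{\mathbb R}(d,k)$ and $N_{\mathbb C}(m,k)$ be the least $N$ admitting a $k$-regular map $\mathbb R^d\to\mathbb R^N$, respectively $\mathbb C^m\to\mathbb C^N$. The problem of determining them goes back to Chebyshev and Borsuk. Throughout, $k\ge2$, and $\alpha_p(k)$ is the sum of the base-$p$ digits of $k$.

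### Previous results

**Upper bounds.** Buczyński, Januszkiewicz, Jelisiejew and Michałek [BJJM] proved
$$N_{\mathbb R}(d,k)\le(d+1)(k-1),\qquad N_{\mathbb C}(m,k)\le(m+1)(k-1).\tag{1}$$
They conjectured that $N_{\mathbb C}(m,k)=m(k-1)+1$.

**Real lower bounds.** Boltyanskii, Ryshkov and Shashkin [BRS] proved $N_{\mathbb R}(d,k)\ge(d+1)k/2$ for even $k$ in 1960. When $d$ is a power of $2$, Cohen–Handel [CH] and Chisholm [C] proved
$$N_{\mathbb R}(d,k)\ge d(k-\alpha_2(k))+\alpha_2(k).$$
This was claimed for all $d$ in [BLZ], but that proof is invalid [BCCLZ]. The corrected bounds in [BCCLZ] use Stiefel–Whitney classes and have main term $2^{\lfloor\log_2d\rfloor}k$. When $d+1$ is a power of $2$, this is the 1960 bound, about half of (1). See also [FH] for $k=4$.

**Complex lower bounds.** The bound $N_{\mathbb C}(m,k)\ge m(k-\alpha_p(k))+\alpha_p(k)$ is known when $k=p$, or when $m$ is a power of the prime $p$ [BCLZ]. For general $m$ and $k=4,8,9$, the lower bounds recorded in [BJJM] are $2m+1$, $6m+1$, $6m+1$. The conjectured values are $3m+1$, $7m+1$, $8m+1$.

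### New results

**Theorem A.**

1. For every $k$ there is $C_k$ such that, for all $d\ge2$,
$$N_{\mathbb R}(d,k)\ge(k-\alpha_2(k))d-C_k\log^2d.$$
Hence $N_{\mathbb R}(d,k)=(k-1)d+O_k(\log^2d)$ if $k$ is a power of $2$.
2. As $k\to\infty$, we have $N_{\mathbb R}(d,k)=(1+o(1))\,dk$ uniformly for $d\ge3\log_2k$.

**Theorem B.** For every $k$ there is $C_k$ such that, for all primes $p$ and all $m\ge2$,
$$N_{\mathbb C}(m,k)\ge(k-\alpha_p(k))m-C_k\log^2m.$$
Hence $N_{\mathbb C}(m,k)=(k-1)m+O_k(\log^2m)$ for every prime power $k$.

The method also applies to the Grünbaum–Hadwiger–Ramos problem. Let $\Delta(j,k)$ be the least $d$ such that any $j$ absolutely continuous probability measures on $\mathbb R^d$ can be cut simultaneously into $2^k$ equal parts by $k$ hyperplanes.

Ramos [R] proved $\Delta(j,k)\ge\lceil(2^k-1)j/k\rceil$ and conjectured equality. Soberón [So] and Frick [F] recently disproved exact equality. The general upper bound of Mani-Levitska, Vrećica and Živaljević [MVZ] is $\Delta(2^t+e,k)\le2^{t+k-1}+e$ for $0\le e<2^t$. It exceeds the lower bound by a factor of order $k$.

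**Theorem C.** For every $k$,
$$\Delta(j,k)=\frac{2^k-1}{k}\,j+O_k(\log^2j).$$

We do not settle the exact conjecture of [BJJM], and we obtain nothing new for fixed $d$ as $k\to\infty$.

All three results follow from Theorem D below. It builds on an idea used by Astey [A] and Davis [Da] for two projective spaces: in Brown–Peterson cohomology, a factor $2$ can be traded for a product of Euler classes. Drinfeld's level structures let us do this for groups of any rank.

## 2. A Borsuk–Ulam theorem

Fix a prime $p$, and put $G=\mathbb F_p^n$ and $\zeta=e^{2\pi i/p}$. For a linear form $\ell$ in $x_1,\dots,x_n$ over $\mathbb F_p$, let $L_\ell$ be the complex line on which $g\in G$ acts by $\zeta^{\ell(g)}$.

For $1\le c<p$, the map $z\mapsto z^c/|z|^{c-1}$ is a norm-preserving $G$-map $L_\ell\to L_{c\ell}$. So, when asking whether a zero-free $G$-map exists, we may replace any character by a nonzero multiple. Let $\Lambda$ be the set of nonzero forms whose last nonzero coefficient is $1$. We lift these forms to $\mathbb Z$ with coefficients in $\{0,\dots,p-1\}$, and put $\delta=\prod_{\ell\in\Lambda}\ell$.

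A nonconstant homogeneous $P\in\mathbb Z[x_1,\dots,x_i]$ is *admissible of level $i$* if $x_i^{\deg P}$ has coefficient $1$ and $P$ is, modulo $p$, a product of forms in $\Lambda$. Let $L_P$ be the direct sum of the corresponding lines.

Let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and put $S=\mathcal O[[x_1,\dots,x_n]]$. Let $\mathcal K_0$ be the power series ring over $\mathcal O$ in $x_1/x_2,\dots,x_{n-1}/x_n$, with these ratios inverted. Put $\mathcal K=\mathcal K_0((x_n))\supset S$.

Elements of $\mathcal K$ are series in Laurent monomials whose total degrees are bounded below. An admissible $P$ of level $i$ is a unit of $\mathcal K$. Its inverse is the expansion in descending powers of $x_i$, and has negative powers of no other variable.

For $F\in\mathcal K$, let $\langle F\rangle$ be the finite sum of the terms in which *all* exponents are negative. The series with $\langle F\rangle=0$ form an $S$-submodule. We regard $\langle F\rangle$ as an element of the quotient $H$, which is free over $\mathcal O$ on the negative monomials.

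Let $\nu(F)$ be the least $p$-adic valuation of a coefficient of $\langle F\rangle$, or $\infty$ if $\langle F\rangle=0$. Then
$$\nu(sF)\ge\nu(F)\qquad(s\in S).\tag{2}$$

We use multi-index notation, with $\mathbf 1=(1,\dots,1)$ and coordinatewise inequalities. The unit sphere of $V$ is $\mathbb S(V)$.

**Theorem D.** Let $(P_\lambda)$ be a finite list of admissible polynomials whose product is divisible by $\delta$ modulo $p$. For vectors $v,w$ of nonnegative integers, put
$$V_i=\bigoplus_{P_\lambda\text{ of level }i}L_{P_\lambda}^{\oplus v_\lambda},\qquad W=\bigoplus_\lambda L_{P_\lambda}^{\oplus w_\lambda}.$$
Suppose that an integer vector $a$ and an integer $\nu_0\ge0$ satisfy
$$\nu(P^a)\le\nu_0,\qquad w-v+\rho\mathbf 1\le a,\qquad\text{where }\rho=p\nu_0(\nu_0+1)/2.$$
Then every continuous $G$-map $\mathbb S(V_1)\times\dots\times\mathbb S(V_n)\to W$ has a zero.

The case $\nu_0=0$ is the usual mod $p$ Euler class criterion. It matters for Theorem A(2) that $\rho$ does not depend on $n$.

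## 3. Proof of Theorem D

By (2), $\langle P^{w-v}\rangle\ne0$. Thus every variable occurs with a negative exponent, and every $V_i$ is nonzero. Put $h=p^n-1$.

We use three standard facts.

**(F1)** Morava $E$-theory of height $n$ is an even periodic $E_\infty$-ring with $E_0=\mathcal O[[u_1,\dots,u_{n-1}]]$ [GH]. Its formal group law $\mathbb G$ can be obtained from the universal $p$-typical law by sending Araki's $i$-th generator to $u_i$, where $u_n=1$ and $u_i=0$ for $i>n$. With $u_0=p$, the series $[p](t)$ is the formal sum of the terms $u_it^{p^i}$ [Ra, A2.2].

**(F2)** The $E_0$-algebra $D$ of full level-$p$ structures is a complete regular local ring of dimension $n$, with residue field $\overline{\mathbb F}_p$ and maximal ideal $\mathfrak m=(x_1,\dots,x_n)$ [Dr, Prop. 4.3]. For $\ell=\sum c_ix_i$, let $e_\ell\in D$ be the formal sum of the $[c_i](x_i)$. Then $[p](t)$ is a unit times $\prod_\ell(t-e_\ell)$, where $\ell$ runs over all $p^n$ linear forms.

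**(F3)** If $R$ is an even $E_\infty$-ring and $b\in\pi_0R$ is not a zero divisor, then $R/b$ has a unital product in the homotopy category of $R$-modules [St, Prop. 3.1].

For $V=\bigoplus L_\ell$, write $e(V)=\prod e_\ell\in D$.

**Lemma 1.**

(a) $D=S/(p-g)$ for some $g\in(x)^h$ whose degree-$h$ part is, modulo $p$, a nonzero scalar multiple of $\delta^{p-1}$.

(b) For admissible $P$, the element $e(L_P)$ has a lift $P+r\in S$ with $r\in(x)^{\deg P+h}$.

*Proof.* The coefficient of $t$ in (F2) shows that $p$ is a unit times $\prod_{\ell\ne0}e_\ell$. Since $e_\ell\equiv\ell\pmod{\mathfrak m^2}$, this provides $g$. The ring $S/(p-g)$ is regular of dimension $n$ and surjects onto $D$, so it equals $D$. This proves (a).

Consider orders with respect to the maximal ideal of $D[[t]]$. The initial forms of the terms $u_it^{p^i}$ have different degrees in $t$, so they cannot cancel. The order of their formal sum is therefore the least of their orders. By (F2), this order is $p^n$. Hence $u_i\in\mathfrak m^{p^n-p^i}$ for $i\le n$.

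A coefficient of $\mathbb G(X,Y)$ in total degree $j\ge2$ is homogeneous of weight $j-1$ in Araki's generators, where the $i$-th generator has weight $p^i-1$. Each of its monomials thus contains some $u_i$ with $p^i\le j$. It follows that
$$\mathbb G(X,Y)\equiv X+Y\pmod{\mathfrak m^{h+1}}\qquad(X,Y\in\mathfrak m).$$
So $e_\ell\equiv\ell\pmod{\mathfrak m^{h+1}}$. Multiplying these congruences and using $p\in\mathfrak m^h$ proves (b). ∎

**Lemma 2.** If there is a zero-free $G$-map $Y=\prod\mathbb S(V_i)\to W$, then $e(W)\in(e(V_1),\dots,e(V_n))$ in $D$.

*Proof.* Embed $G$ in $T=(S^1)^n$, and extend the representations to $T$ using the integer lifts. Let $R=E^{BT_+}$, so that $\pi_0R=E_0[[x_1,\dots,x_n]]$.

The space $T/G$ is a product of $n$ representation circles, with Euler classes $[p](x_i)$. The Borel construction $Y_{hG}=(Y\times T/G)_{hT}$ is therefore a fibre product of $2n$ sphere bundles over $BT$. The Gysin cofibre sequences give an equivalence of $R$-modules under $R$,
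$$E^{(Y_{hG})_+}\simeq\bigotimes_iR/e(V_i)\ \otimes\ \bigotimes_iR/[p](x_i).\tag{3}$$
Here tensor products are over $R$, and Euler classes are taken in $\pi_0R$.

Let $J$ be the kernel of the surjection $\pi_0R\to D/(e(V_1),\dots,e(V_n))$. The kernel of $\pi_0R\to D$ is generated by a regular sequence, because both rings are regular local. The initial form of $e(V_i)$ involves only $x_1,\dots,x_i$ and is monic in $x_i$. So the $e(V_i)$ form a system of parameters of $D$, and hence a regular sequence.

Thus $J$ is generated by a regular sequence $b_1,\dots,b_{2n}$. Put $Q=\bigotimes R/b_i$. Then $\pi_0Q=\pi_0R/J$, and $Q$ has a unital product by (F3).

Each element $b$ being killed in (3) lies in $J$, so the unit $R\to Q$ extends over $R/b$. Multiplying these extensions shows that the unit factors through (3). A zero-free map makes $e(W)$ vanish in $E^0(Y_{hG})$. Therefore $e(W)\in J$. ∎

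*Proof of Theorem D.* The numbers $\theta_t=\nu(P^{w-v+t\mathbf 1})$ are nondecreasing in $t$, and $\theta_\rho\le\nu_0$. Choose the least $t\ge0$ with $t\ge p\theta_t(\theta_t+1)/2$, and put $\theta=\theta_t$.

Then $t\ge p\theta$. Also $\theta_{t-p\theta}=\theta$, since otherwise $t-p\theta$ would be a smaller choice. So the vector $b=w-v+(t-(p-1)\theta)\mathbf 1$ satisfies $b\ge w-v$ and
$$\nu(P^{b-\theta\mathbf 1})=\nu(P^b)=\nu(P^{b+(p-1)\theta\mathbf 1})=\theta.\tag{4}$$

Suppose that a zero-free map exists. Let $\varepsilon_\lambda=P_\lambda+r_\lambda$ be the lifts from Lemma 1(b). They are units in $\mathcal K$. If $P_\lambda$ has level $i$, then $\varepsilon_\lambda^{-1}$ has negative powers of $x_i$ only.

Lemma 2 gives $s_0,\dots,s_n\in S$ with
$$\varepsilon^w=(p-g)s_0+\sum_{i=1}^ns_i\prod_{P_\lambda\text{ of level }i}\varepsilon_\lambda^{v_\lambda}.$$
After division by $\varepsilon^v$, the $i$-th summand has no negative powers of $x_i$. Hence $\langle\varepsilon^{w-v}\rangle\in(p-g)H$, and so
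$$\langle\varepsilon^b\rangle\in(p-g)H.\tag{5}$$

Filter $H$ by giving $p^jx^\beta$ the order $hj+\sum\beta_i$. The associated graded module is $(H/pH)[\pi]$, where $\pi$ is the initial form of $p$. Put $d_0=\deg P^b$ and expand
$$\varepsilon^b=\sum_{\kappa\ge0}\binom b\kappa r^\kappa P^{b-\kappa}.$$
All monomials in the $\kappa$-th term have degree at least $d_0+h|\kappa|$. If $|\kappa|\le\theta$, the image of that term in $H$ is also divisible by $p^\theta$, by (2) and (4). Thus every term with $\kappa\ne0$ has order at least $d_0+h(\theta+1)$ in $H$.

The remaining term is $\langle P^b\rangle=p^\theta\xi$, where $\xi$ has nonzero reduction $\bar\xi$. It has order $d_0+h\theta$. So the initial form of $\langle\varepsilon^b\rangle$ is $\pi^\theta\bar\xi$.

Multiplication by $p-g$ induces multiplication by $\pi-c\delta^{p-1}$, with $c\ne0$. This operator is injective because it is monic in $\pi$. By (5), $\pi^\theta\bar\xi$ therefore lies in its image. Substituting $\pi=c\delta^{p-1}$ gives
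$$\delta^{(p-1)\theta}\bar\xi=0.$$
Since $\delta$ divides $\prod P_\lambda$ modulo $p$, this implies $\nu(P^{b+(p-1)\theta\mathbf 1})>\theta$, contradicting (4). ∎

## 4. Regular maps

**Proposition 3.** Fix $k_0=p^{n_1}+\dots+p^{n_B}$ with $B\ge1$ and all $n_b\ge1$. There is a constant $C$ with the following property. Suppose $m\ge2$ and $0\le(p-1)s\le m-C\log^2m$. If $f:\mathbb C^m\to\mathbb C^N$ is $p^sk_0$-regular, then
$$N\ge p^s\big((k_0-B)m-C\log^2m\big).$$
For $p=2$, regularity over $\mathbb R$ suffices.

All constants in the proof are independent of $m$ and $s$. Put $n_*=\sum n_b$.

### Step 1: The polynomials

As coordinates on $G$ we take, in order, $z_1,\dots,z_s$, then $y_{b,i}$ for $1\le b\le B$ and $1\le i<n_b$, and finally $\tau$. Define the *chains*
$$\mathbf c_b=(z_1,\dots,z_s,y_{b,1},\dots,y_{b,n_b-1},\tau).$$
A *node* is a nonempty initial segment of a chain. The $s$ *upper* nodes $(z_1,\dots,z_i)$ are shared by all chains. The other $n_*$ nodes are labelled by their chain. The nodes $\mathbf c_b$ themselves are *final*.

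Put $A_\emptyset(X)=X$. For a node $I=(I',t)$ with last variable $t$, define
$$P_I=A_{I'}(t),\qquad A_I(X)=A_{I'}(X)^p-P_I^{p-1}A_{I'}(X).\tag{6}$$
By induction, $A_I(X)$ modulo $p$ is $\mathbb F_p$-linear in $X$ and equals $\prod_\ell(X+\ell)$, where $\ell$ runs over all linear forms in the variables of $I$. So $P_I$ is admissible of degree $p^{|I|-1}$. Its factors modulo $p$ are the forms $t+\ell$ with $\ell$ in the variables of $I'$.

Let $\Lambda'\subset\Lambda$ consist of the forms not involving $z$. For $\ell\in\Lambda'$, obtain $Q_\ell$ from $\ell$ by replacing each variable $t$ with $A_{(z_1,\dots,z_s)}(t)$. This polynomial is admissible and reduces to $\prod_{c\in\mathbb F_p^s}(\ell+c\cdot z)$.

Our list consists of all $P_I$, all $Q_\ell$, and $\tau$. Its product is divisible by $\delta$ modulo $p$.

### Step 2: The test map

We adapt the classical "epicycle" configurations described in [BCCLZ]. For a node $I$, let $G_I=\mathbb F_p^I$ be the corresponding quotient of $G$. A *fibre* of $G_I$ is a set of $p$ elements differing only in the last coordinate.

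Let $U_I$ be the space of functions $G_I\to\mathbb C^m$ that sum to zero on each fibre, with $G$ acting by translation. Up to multiples of characters, $U_I=L_{P_I}^{\oplus(p-1)m}$. Put
$$Y=\prod_{I\text{ not final}}\mathbb S(U_I)\times\mathbb S\Big(\bigoplus_bU_{\mathbf c_b}\Big).$$
There is one sphere for each variable.

For $u\in Y$ and $g\in G_I$, list in increasing order the $p-1$ distances from $u_I(g)$ to the values at the other elements of its fibre. This defines $p-1$ functions on $G_I$. Taking them modulo constants, for all $I$, gives a continuous $G$-map
$$\Psi:Y\to\bigoplus_I(\mathbb C^{G_I}/\mathbb C)^{\oplus(p-1)}.$$

Suppose $\Psi(u)=0$. Then, for each $I$, all values of $u_I$ occur with the same multiplicity in all fibres. This multiplicity divides $p$. So either $u_I$ is injective on every fibre, or $u_I=0$. The first alternative holds at every nonfinal node and at some final node.

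Choose distinct $q_1,\dots,q_B\in\mathbb C^m$. For $g\in G_{\mathbf c_b}$, put
$$X_b(g)=q_b+\sum_{I\text{ a node of }\mathbf c_b}\epsilon^{|I|}u_I(g),$$
and define
$$\Phi(u)=\sum_b\sum_{g\in G_{\mathbf c_b}}\zeta^{\tau(g)}f(X_b(g)).$$
This is a $G$-map $Y\to L_\tau^{\oplus N}$.

On the compact set $\Psi^{-1}(0)$, the distances within fibres at nonfinal nodes have a positive lower bound. Fix $\epsilon>0$ small enough. Then, on this set, $X_b(g)=X_{b'}(g')$ forces $b=b'$ and forces $g,g'$ to lie in one fibre.

Chains with $u_{\mathbf c_b}=0$ contribute zero to $\Phi$. The remaining chains give a nonempty set of at most $p^sk_0$ distinct points, all with nonzero coefficients. These coefficients are real if $p=2$. By regularity, $(\Psi,\Phi)$ has no zero.

In the notation of Theorem D, we may take the following multiplicities.

| Polynomial | $v$ | $w$ |
|---|---|---|
| $P_I$, $I$ upper | $(p-1)m$ | $(p-1)^2(s+n_*)$ |
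| other $P_I$ | $(p-1)m$ | $(p-1)^2n_*$ |
| $Q_\ell$ | $0$ | $0$ |
| $\tau$ | $0$ | $N$ |

### Step 3: A coefficient of small valuation, for $s=0$

Let $(t_1,\dots,t_l)$ be a node, and let $P_1,\dots,P_l$ be the polynomials of its initial segments. The series
$$Z=\prod_{i=1}^lt_i^{p^{i-1}-1}P_i^{-1}\tag{7}$$
is homogeneous of degree $-l$. Its coefficient at $(t_1\cdots t_l)^{-1}$ is $1$, as one sees by extracting the coefficients of $t_l^{-1},t_{l-1}^{-1},\dots$ in turn.

Let $s=0$, $1\le\mu\le m$ and $M=(p-1)\mu+1$. Write $\mathbf c_b=(t_1,\dots,t_l,\tau)$, with $l=n_b-1$, and put $A_i=A_{(t_1,\dots,t_i)}(\tau)$. By (6),
$$A_i^{-j}=\sum_{e\ge0}\binom{j+e-1}{e}P_i^{(p-1)e}A_{i-1}^{-pj-(p-1)e}.$$
Iterating expands $P_{\mathbf c_b}^{-M}=A_l^{-M}$ as a sum over $(e_1,\dots,e_l)$. Multiply by $\prod_it_i^{p^{i-1}-1}P_i^{-M}$ and take the coefficient of $(t_1\cdots t_l)^{-1}$.

A term with some $e_i>\mu$ has no negative power of $t_i$, so it contributes nothing. A term with all $e_i\le\mu$ and some $e_i<\mu$ has degree less than $-l$ in the $t$'s, so it also contributes nothing. By (7), the result is
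$$\tau^{-j_0}\prod_{i=1}^l\binom{j_i+\mu-1}{\mu},\qquad j_i=p^{l-i}(p\mu+1)-\mu.$$

Here $j_0\ge(p^{n_b}-1)\mu+1$. By Kummer's theorem, each binomial coefficient has valuation $O(\log m)$. Different chains share only the variable $\tau$. Multiplying over $b$ and using (2), we obtain
$$\nu(F)\le\nu_0,\qquad F=\tau^{(k_0-B)\mu}\prod_IP_I^{-M},\tag{8}$$
for an integer $\nu_0=O(\log m)$ independent of $\mu$. Put $\rho=p\nu_0(\nu_0+1)/2$.

### Step 4: Inserting the remaining characters

Still with $s=0$, let $\Gamma=\prod_{\ell\in\Lambda'}\ell^\rho$ and $\gamma=\deg\Gamma=O(\log^2m)$. Set
$$\mu=m-(p-1)n_*-\rho-\gamma-1,\qquad N_1=(k_0-B)\mu-\gamma.$$
Both numbers are positive if $C$ is large enough. Put $F'=\tau^{N_1}\prod_IP_I^{-M-\gamma}$. We claim that
$$\nu(\Gamma F')\le\nu_0.\tag{9}$$

Let $\partial^{[\sigma]}=\partial^\sigma/\sigma!$. These operators preserve integrality, and they never turn a nonnegative exponent into a negative one. So they do not decrease $\nu$.

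The lexicographically leading monomial $x^\beta$ of $\Gamma$, with later variables taken larger, has coefficient $1$. Thus $\partial^{[\beta]}\Gamma=1$, and the Leibniz rule gives
$$F=\sum_{\sigma+\sigma'=\beta}(-1)^{|\sigma'|}\,\partial^{[\sigma]}\big(\Gamma\,\partial^{[\sigma']}F\big).$$
Since $|\sigma'|\le\gamma$, each $\partial^{[\sigma']}F$ is an integer polynomial times $F'$. Hence $\nu(F)\ge\nu(\Gamma F')$, and (9) follows from (8).

### Step 5: General $s$

Consider
$$\widetilde F=\tau^{p^sN_1}\prod_{\ell\in\Lambda'}Q_\ell^\rho\prod_{I\text{ not upper}}P_I^{-M-\gamma}.$$
This series has no negative powers of the $z_i$. By (6), its value at $z=0$ is $\Gamma F'$ with every variable raised to the power $p^s$.

Let $Z$ be the series (7) for $(z_1,\dots,z_s)$. The coefficient of $(z_1\cdots z_s)^{-1}$ in $Z\widetilde F$ is $\widetilde F|_{z=0}$. By (9) and (2),
$$\nu\Big(\widetilde F\prod_{I\text{ upper}}P_I^{-1}\Big)\le\nu_0.$$

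The exponent vector $a$ of this product has entries $-1$, $-M-\gamma$, $\rho$ and $p^sN_1$ in the four rows of the table. The inequality $w-v+\rho\le a$ holds in the first row by the assumption on $s$. It holds in the second by the choice of $\mu$, and in the third trivially.

Since a zero-free map exists, Theorem D shows that it fails in the fourth row. Thus $N>p^sN_1-\rho$, which proves Proposition 3. ∎

### Proofs of Theorems A and B

If $k<p$, the lower bound in Theorem B is trivial. Otherwise, obtain $k_0$ by setting the last base-$p$ digit of $k$ to zero. Write $k_0$ as a sum of $B=\alpha_p(k_0)$ powers of $p$, so that $k_0-B=k-\alpha_p(k)$. Proposition 3 with $s=0$ gives the lower bound in Theorem B. The finitely many excluded values of $m$ are absorbed in $C_k$.

A real $k$-regular map $\mathbb R^d\to\mathbb R^N$ gives a map $\mathbb C^{\lfloor d/2\rfloor}\to\mathbb C^{\lceil N/2\rceil}$ that is $k$-regular over $\mathbb R$. So the case $p=2$ gives the lower bound in Theorem A(1). The matching upper bounds are (1).

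For Theorem A(2), fix $t\ge1$. Every $k\ge2^t$ satisfies $2^sk_0\le k<2^s(k_0+2)$ for some $s\ge0$ and some even $k_0\in[2^t,2^{t+1})$. There are finitely many such $k_0$, and each has $\alpha_2(k_0)\le t$.

Since $s\le\log_2k\le d/3$, Proposition 3 applies for all large $k$. Uniformly in $d\ge3\log_2k$, it gives
$$\frac{N_{\mathbb R}(d,k)}{dk}\ge\frac{k_0-t}{k_0+2}-o(1)\ge1-\frac{t+2}{2^t}-o(1).$$
As $t$ is arbitrary, this and (1) finish the proof. ∎

## 5. Hyperplane equipartitions

Here we need a nearly central coefficient of $\delta^j$ with small valuation. We obtain it from a $p$-adic analogue of the theorem of Duistermaat and van der Kallen on constant terms [DK].

**Proposition 4.** Let $f\in\mathbb Z[t_1^{\pm1},\dots,t_r^{\pm1}]$ have an $r$-dimensional Newton polytope $\Pi$ with unimodular normal fan. Suppose its coefficients at the vertices are prime to $p$. Let $y$ be an interior point of $\Pi$. There is $C$ such that, for each $j\ge2$, the polynomial $f^j$ has a coefficient of valuation at most $C\log j$ at an exponent within distance $C$ of $jy$.

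*Proof.* We may assume that $j$ is large.

Let $X$ be the smooth projective toric scheme of $\Pi$ over $\mathbb Z_p$. For a nonempty face $F$, let $U_F$ be the complement of $\{f=0\}$ in the corresponding closed toric stratum. It is smooth and affine, with nonempty geometrically connected special fibre.

Let $\Omega^i(J)$ be the $\mathbb Z_p$-module of regular $i$-forms on $U_\Pi$ with pole divisor bounded by $J\cdot\{f=0\}$. Its elements are the sums
$$f^{-J}\sum_{b\in J\Pi\cap\mathbb Z^r}t^b\omega_b.$$
Here $\omega_b$ is a $\mathbb Z_p$-combination of $i$-fold products of forms $d\log t^a$, with $a$ parallel to the smallest face of $J\Pi$ containing $b$. Thus $\Omega^i(J)$ is graded by the *exponent* $b$.

Restriction to $U_F$ kills the terms with $b\notin JF$. The differential maps $\Omega^i(J)$ to $\Omega^{i+1}(J+1)$ and moves exponents by vectors in $\Pi$.

**(a) A nonzero class.** Let $\Omega_F^\dagger$ be the Monsky–Washnitzer complex of $U_F$ over $\mathbb Q_p$. It consists of series of forms whose valuations grow at least linearly in the pole order. Frobenius $\varphi:t\mapsto t^p$ acts on it.

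Its cohomology is finite-dimensional [Be], and $H^0=\mathbb Q_p$. The eigenvalues of $\varphi$ on $H^i$ have weights at least $i$ [Ch]. In particular, $\varphi-1$ is bijective on $H^i$ for $i>0$.

Let $C_*(\Pi)$ be the cellular chain complex of $\Pi$. Put $K=\bigoplus_F\Omega_F^\dagger[F]$, with $\omega[F]$ in degree $\deg\omega-\dim F\le0$. Its differential is
$$\mathbf d(\omega[F])=d\omega\,[F]+(-1)^{\deg\omega}\omega\,\partial[F],$$
where $\omega$ is restricted to each boundary face.

Constant functions form a subcomplex $C_*(\Pi;\mathbb Q_p)$, fixed by $\varphi$. Filtering by $\dim F$ shows that $\varphi-1$ is bijective on the cohomology of the quotient complex. So the connecting maps vanish. Hence, for a vertex $v$, the class $c\in H^0(K)$ of $1[v]$ is nonzero.

**(b) A bound on divisibility.** We claim that if $c$ is represented by $p^\theta\eta[\Pi]$ with $\eta\in\Omega^r(J)$, then
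$$\theta\le r\log_pJ+O(1).\tag{10}$$

Let $\mathcal B$ be the set of series $\sum_{i\ge0}p^i\eta_i[\Pi]$ with $\eta_i\in\Omega^r(i+1)$. It is the unit ball of a Banach space $\mathcal B_{\mathbb Q}\subset K^0$. We first show that its image in the finite-dimensional space $H^0(K)$ is bounded.

Choose a complement $K'$ to $\mathbf dK^{-1}$ in $K^0$. Write $K^{-1}$ as an increasing union of Banach spaces $K_l$, according to the rate of growth of valuations. For each $l$, the triples $(\beta,\kappa,\kappa')\in\mathcal B_{\mathbb Q}\times K_l\times K'$ with $\beta=\mathbf d\kappa+\kappa'$ form a Banach space. The projections of these spaces cover $\mathcal B_{\mathbb Q}$. By the Baire and open mapping theorems, one projection is onto and open. So $\beta\mapsto\kappa'$ is bounded.

Now choose a power $q$ of $p$ with $J\le q<pJ$. We use Dwork's operator $\psi$, the normalized trace of $t\mapsto t^q$. It sends $t^b\omega_b$ to $q^{-\deg\omega_b}t^{b/q}\omega_b$ if $b\in q\mathbb Z^r$, and to zero otherwise. It satisfies $\psi(A/f(t^q)^i)=\psi(A)/f^i$.

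Write $f^q=f(t^q)-pg$. By this identity, overconvergent forms can be expanded with powers of $f(t^q)$ as denominators. Thus $\psi$ acts on each $\Omega_F^\dagger$. The formulas show that it commutes with $d$ and with restrictions, and that it fixes $c$.

Writing $\eta=A/f^q$, we have
$$\eta=\sum_{i\ge0}\frac{p^iAg^i}{f(t^q)^{i+1}},\qquad\text{so}\qquad\psi(\eta)[\Pi]\in q^{-r}\mathcal B.$$
Hence $c$ lies in the image of $p^\theta q^{-r}\mathcal B$. Since $c\ne0$ and the image of $\mathcal B$ is bounded, (10) follows.

**(c) A representative with exponents near $jy$.** Let $\sigma_F$ be the cone of vectors $u$ such that $\langle u,\cdot\rangle$ attains its minimum over $\Pi$ on all of $F$. The vertex cones cover $\mathbb R^r$, and $\sigma_\Pi=\{0\}$. An intersection of cones $\sigma_F$ is the cone of the smallest face containing all those $F$.

We construct chains
$$\Theta_i=\sum_{\dim F=i}\eta_F[F]\in\Omega^i(j+i)\otimes C_i(\Pi)\qquad(0\le i\le r)$$
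with $\sum_v\eta_v=1$ and $\partial\Theta_{i+1}=(-1)^id\Theta_i$. The exponents of $\eta_F$ will lie within $O(1)$ of $jy+\sigma_F$, uniformly in $j$.

For $i=0$, write $1=f^j/f^j$. Assign each term of the numerator, with exponent $b$, to a vertex $v$ such that $b-jy\in\sigma_v$.

Suppose $\Theta_0,\dots,\Theta_i$ are constructed. Then $d\Theta_i$ is a cycle for $\partial$ in the augmented chain complex, and so is its component at each exponent $b$. This component involves only faces $F$ for which $b-jy$ is within $O(1)$ of $\sigma_F$.

Let $F^*$ be the smallest face containing these faces. For a fixed finite family of polyhedral cones, the distance to the intersection is at most a constant times the largest distance to a member. So $b-jy$ is within $O(1)$ of $\sigma_{F^*}$.

Fill the cycle inside $F^*$, using a fixed integral contraction of the augmented chain complex of $F^*$. Every face $F'\subseteq F^*$ satisfies $\sigma_{F'}\supseteq\sigma_{F^*}$, so the condition on exponents is preserved. Summing over $b$ and multiplying by $(-1)^i$ defines $\Theta_{i+1}$.

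The exponents of $\eta_\Pi$ lie within $O(1)$ of $jy$. Each step was integral and moved exponents by $O(1)$. Hence there is $C$ such that, if $p^\theta$ divides all coefficients of $f^j$ within distance $C$ of $jy$, then
$$\eta_\Pi\in p^\theta\Omega^r(j+r).\tag{11}$$

The sum $\Theta=\sum\Theta_i$ is a cycle in $\Omega^\bullet(U_\Pi)\otimes C_*(\Pi)$. The augmentation from this complex to $\Omega^\bullet(U_\Pi)$ is a quasi-isomorphism, and it sends both $\Theta$ and $1[v]$ to $1$. Restricting the coefficient of $[F]$ to $U_F$ is a chain map to $K$. So the image of $\Theta$ represents $c$.

Finally, a proper face $F$ is disjoint from $y+\sigma_F$. Indeed, if $z\in F$ and $z-y\in\sigma_F$, then $\langle z-y,z\rangle\le\langle z-y,y\rangle$. This forces $z=y$, although $y$ is interior.

The two sets are therefore at positive distance. For large $j$, the exponents of $\eta_F$ miss $(j+\dim F)F$, and so $\eta_F|_{U_F}=0$. Thus $c$ is represented by $\eta_\Pi[\Pi]$ alone. Combining (10) and (11) proves the proposition. ∎

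*Proof of Theorem C.* Take $p=2$ and $n=k$. The Newton polytope of
$$\delta=\prod_{\emptyset\ne I\subseteq\{1,\dots,k\}}\ \sum_{i\in I}x_i$$
is the permutohedron whose vertices are the permutations of $(1,2,\dots,2^{k-1})$. The vertex coefficients are $1$. The normal fan is the braid fan, which is unimodular.

Set $x_k=1$ and apply Proposition 4 at the barycentre. It shows that $\delta^J$ has a coefficient of valuation at most $C\log J$ at a monomial whose exponents are all $(2^k-1)J/k+O(1)$.

Put
$$\nu_0=\lceil C\log j\rceil,\qquad\rho=\nu_0(\nu_0+1),\qquad J=\lceil j/2\rceil+\rho.$$
For large $j$ we have $J\le j$. So some integer $m=(2^k-1)J/k+O(1)$ satisfies
$$\nu\big(\delta^J(x_1\cdots x_k)^{-m}\big)\le\nu_0.$$
By Theorem D, applied to the list $\Lambda$, every $G$-map
$$(S^{2m-1})^k\to\bigoplus_{\ell\in\Lambda}L_\ell^{\oplus\lceil j/2\rceil}$$
has a zero.

Given measures $\mu_1,\dots,\mu_j$ on $\mathbb R^{2m-1}$, the standard test map is of this form. Its real coordinates are
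$$(v_1,\dots,v_k)\longmapsto\int\prod_{i\in I}\operatorname{sign}\langle v_i,(1,x)\rangle\,d\mu_l(x)\qquad(I\ne\emptyset,\ 1\le l\le j).$$
By Fourier inversion on $\{\pm1\}^k$, a zero is an equipartition. Hence
$$\Delta(j,k)\le2m-1=\frac{2^k-1}{k}\,j+O_k(\log^2j).$$
The lower bound is Ramos's. ∎
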